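\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\g{{\mathfrak g}}
\def\hs{{\mathfrak h}}
\def\Vm{{\mathbb V}}
\def\cO{{\mathcal O}}
\def\cH{{\mathcal H}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cG{{\mathcal G}}
\def\cP{{\mathcal P}}
\def\cW{{\mathcal W}}
\def\cF{{\mathcal F}}
\def\cB{{\mathcal B}}
\def\se{{\mathsf e}}
\def\sh{{\mathsf h}}
\def\sff{{\mathsf f}}
\def\tG{\widetilde{G}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mm}[4]{\left(\begin{smallmatrix} #1 & #2\\ #3 & #4\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ad}{Ad}
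\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\den}{den}

\begin{document}
\title{Algebraic cusp forms on $G_2$ and its double cover over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quaternionic cusp forms on split $G_2$ over a totally real field $F$, and on its metaplectic double cover. In every level and every weight, integral or half-integral, scalar or vector-valued, we prove that they have a basis with Fourier coefficients in the cyclotomic extension of the Galois closure of $F$. This covers all quaternionic discrete series. The proof characterizes the Fourier coefficients of cusp forms by the condition that certain polynomial moments of them are coefficients of holomorphic Hilbert modular forms. The circle method shows that this condition forces convergence.
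\end{abstract}
\maketitle

\section{Introduction}
The modular forms on $G_2$ of Gan, Gross and Savin \cite{GGS} are automorphic forms which are quaternionic at infinity in the sense of Gross and Wallach \cite{GW}. Their Fourier coefficients are indexed by binary cubic forms with real roots, and are normalized by the Whittaker functions of \cite{QDS}. As $G_2$ has no Shimura variety, there is no evident reason for these numbers to be algebraic. By restricting theta lifts from $\mathrm{SO}(4,4)$, Pollack \cite{SK} produced nonzero cusp forms of arbitrarily large weight with algebraic coefficients. He then proved that the cusp forms of even weight at least $6$ have a basis with cyclotomic coefficients \cite{ETF}. In \cite{AC} he proved algebraicity for $F_4$, $E_6$, $E_7$ and $E_8$, using a parabolic subgroup which has no analogue in $G_2$.

These theorems concern linear groups over $\Q$ and scalar weights. However, modular forms on $G_2$ also arise over totally real fields \cite{BHLS} and in half-integral weight \cite{LP}, and most quaternionic discrete series do not have scalar weight. We treat these three extensions together, with no lower bound on the weight.

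Let $F$ be a totally real field. A \emph{weight} is a pair $(\ell,n)$ of tuples indexed by the real places $v$, with $\ell_v\in\frac12\Z_{>0}$ all congruent modulo $\Z$, and $n_v\in\Z_{\ge0}$. At $v$ it corresponds to the representation $\Sym^{2\ell_v+n_v}\boxtimes\Sym^{n_v}$ of $\SU(2)\times\SU(2)$. The representations with $\ell_v>1$ are exactly the minimal $K$-types of the quaternionic discrete series of $G_2(\R)$ and of its double cover. Scalar weight means $n=0$. Write $S_{\ell,n}(K')$ for the space of cusp forms of weight $(\ell,n)$ and level $K'$, and $L\subseteq\C$ for the field generated by the conjugates of $F$ and all roots of unity.

\begin{theorem}\label{thm:main}
For every totally real field $F$, every weight $(\ell,n)$ and every level $K'$, the space $S_{\ell,n}(K')$ has a basis of forms all of whose Fourier coefficients are defined over $L$.
\end{theorem}

The Fourier coefficients are functions on the finite adelic group, and the theorem concerns all their values. Hence the Hecke operators preserve this $L$-structure, and their eigenvalues are algebraic. We do not prove that denominators are bounded, and we do not treat non-cuspidal forms.

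To explain the proof, suppose $F=\Q$, $n=0$, and write $C(a,b,c,d)$ for the coefficient of $az^3+bz^2+cz+d$. For fixed $a\neq0$, $b$ and $c$, this cubic has real roots when $d$ lies in a bounded interval. We sum $C(a,b,c,d)$ over that interval against the Gegenbauer polynomial of degree $j$ and parameter $\ell$. The resulting numbers turn out to be Fourier coefficients of a holomorphic cusp form of weight $3\ell+1+3j$. The coefficients with $a=0$ give cusp forms of weight $\ell+\frac12$. We call a formal system of coefficients \emph{symmetric} if it has the adelic version of these two properties; see subsection \ref{subsec:systems}.

\begin{theorem}\label{thm:char}
Taking Fourier coefficients identifies $S_{\ell,n}(K')$ with the space of all symmetric systems of weight $(\ell,n)$ and level $K'$. No growth condition on the systems is needed.
\end{theorem}

Symmetry is preserved by $\Aut(\C/L)$, so Theorem \ref{thm:main} follows. The difficulty in Theorem \ref{thm:char} is to bound a single coefficient when only sums over $d$ are controlled. We isolate $d$ by the circle method. On each arc, the Farey fraction changes the level of the holomorphic form, and the distance to the fraction changes its weight. The two costs balance, and a Sturm bound that is uniform in the weight then gives a power saving.

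The plan of deducing algebraicity from automatic convergence, and the use of a quantitative Sturm bound, are Pollack's \cite{AC,ACH}, with an antecedent in \cite{BR}. The forms of weight $\ell+\frac12$ appear in \cite{AC} and \cite{KY}. Multiplicity theorems for the Whittaker functions are due to Wallach \cite{Wal}, Pollack \cite{QDS} and Leslie--Pollack \cite{LP}; we prove the version that we need. We construct these functions as Penrose transforms, an idea taken from \cite{NPV,GNPP}. Functions like our \eqref{eq:Psi} occur in \cite{APP}.

\section{Generalities on $G_2$}
This section fixes notation and reduces automorphy on $G_2$ to automorphy on two Jacobi groups. It also contains the facts that we use about Hilbert modular forms.

\subsection{Definitions and notation}
Let $\cO$, $\A$, $\A_f$ be the integers, adeles and finite adeles of $F$. Write $\Nm$ for the absolute value of the norm, and $\psi$ for the character of $\A/F$ with $\psi_\infty(x)=e^{2\pi i\tr x}$. Inequalities between elements of $F$ are meant at every real place.

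Let $G$ be split $G_2$, with Borel subgroup $B$, maximal torus $T$, short simple root $\alpha$ and long simple root $\beta$. Put $\beta_i=\beta+i\alpha$ and $\delta=3\alpha+2\beta$. Take a Chevalley basis $E_\gamma,H_\gamma$ in which
\[E_i:=E_{\beta_i}=(\mathrm{ad}\,E_\alpha)^iE_\beta/i!,\qquad [E_0,E_3]=E_\delta,\qquad [E_1,E_2]=-3E_\delta.\]
Write $u_\gamma(t)=\exp(tE_\gamma)$, $U_\gamma$ for the root group and $S_\gamma$ for the root $\SL_2$. We abbreviate $u_{\beta_i},U_{\beta_i}$ to $u_i,U_i$. Let $\g=\bigoplus\g_j$ be the grading by $H_\delta$.

The Heisenberg parabolic is $P=MN$, where $N=U_0U_1U_2U_3Z$ has center $Z=U_\delta$, and $M\simeq\GL_2$ contains $S_\alpha$. The group $M$ acts on $Z$ by $\nu=\det$. The other maximal parabolic $Q$ contains $S_\beta$, and its radical $U$ has center $Z_U=U_3U_\delta$.

Let $W$ be the dual of $N/Z$. We identify $w\in W$ with $(a,b,c,d)$, where
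\[w(z):=\langle w,\Ad(u_\alpha(z))E_0\rangle=az^3+bz^2+cz+d,\]
and we put $w\cdot\mu=w\circ\Ad(\mu)$ for $\mu\in M$. The discriminant satisfies $\Delta(w\cdot\mu)=\nu(\mu)^2\Delta(w)$. The leading coefficient $\hs(w)=b^2-3ac$ of the Hessian is $U_\alpha$-invariant, and $t\in T$ multiplies it by $\beta_2(t)^2$.

For real $w\ne0$, write $w\ge0$ if its three roots in $\mathbf P^1$ are real, and $w>0$ if they are also distinct. If $w>0$ then
\begin{equation}\label{eq:syz}
\hs(w)>0,\qquad 27a^2\Delta(w)\le4\hs(w)^3.
\end{equation}
For fixed $a\ne0$, $b$, $c$ with $\hs>0$, the $d$ with $w\geq0$ form an interval of half-length $2\hs^{3/2}/27a^2$.

\subsection{Cusp forms}
Let $\tG(\A)$ be the metaplectic double cover of $G(\A)$. It splits over $G(F)$ and over unipotent subgroups. We work on $\tG(\A)$ throughout; forms of integral weight descend to $G(\A)$. The maximal compact subgroup of $\tG(\R)$ is $K=K_1\times K_2$, the product of a long root and a short root $\SU(2)$.

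Consider one real place. Put $V_n=\Sym^n(\C^2)$ and $\Vm=V_{2\ell+n}\boxtimes V_n$. The complexified tangent space of the symmetric space is $\mathfrak p\simeq V_1\boxtimes V_3$. If $\varphi:\tG(\R)\to\Vm$ satisfies $\varphi(gk)=k^{-1}\varphi(g)$, its derivative along $\mathfrak p$ takes values in
\[(V_{2\ell+n+1}\oplus V_{2\ell+n-1})\boxtimes(V_n\otimes V_3).\]
The Schmid operator $D\varphi$ is the second component of this derivative.

Put $k_0=\ell+1+n/2$. Let $\tau$ be the representation of $M$ on $V_n$ which is standard on $S_\alpha$ and has $\tau(\delta^\vee(t))=t^{-2k_0}$. It is algebraic and defined over $\Q$, up to a factor $\nu^{1/2}$ when $\ell\notin\Z$. On real points we read this factor as $|\nu|^{1/2}$. Let $\se,\sh,\sff$ be the images of $E_\alpha,H_\alpha,E_{-\alpha}$, and let $v_0,\dots,v_n$ be the monomial basis, with $\sh v_i=(2i-n)v_i$. Then $\tau(\beta^\vee(t))=t^{-k_0-\sh/2}$.

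Globally, $V_n$, $\Vm$ and $\tau$ denote tensor products over the real places. For a compact open subgroup $K'\subseteq\tG(\A_f)$, the space $S_{\ell,n}(K')$ consists of the cuspidal automorphic forms $\varphi:G(F)\backslash\tG(\A)/K'\to\Vm$ which are $K$-equivariant and killed by $D$ at every real place. Such forms are bounded.

Let $\varphi_w$ be the Fourier coefficient of $\varphi$ for the character $\psi(\langle w,\cdot\rangle)$ of $N$. It satisfies
\begin{equation}\label{eq:equiv}
\varphi_w(ug)=\psi(\langle w,u\rangle)\varphi_w(g),\qquad \varphi_w(\gamma g)=\varphi_{w\cdot\gamma}(g)\qquad(u\in N(\A),\ \gamma\in M(F)).
\end{equation}
Expanding along $Z_U$ shows that $\varphi$ is equal to
\begin{equation}\label{eq:Phi}
\Phi(g):=\sum_{w:\,a=0}\varphi_w(g)+\sum_{\gamma\in B(F)\backslash Q(F)}\ \sum_{w:\,a\ne0}\varphi_w(\gamma g).
\end{equation}

\subsection{Two Jacobi groups}
We treat two groups $\cH\rtimes S$ in parallel. In each, $\cH$ is a Heisenberg group with polarization $\cX,\cY$.
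\[
\begin{array}{c|ccccccc}
 & S&\cH&\text{center}&\cX&\cY&s&w(m,c,d)\\ \hline
\text{case }P&S_\alpha&N&Z&U_0U_1&U_2U_3&\mm{0}{-1}{1}{0}\in S_\beta&(m,0,c,d)\\
\text{case }Q&S_\beta&U/Z_U&U_2&U_\alpha&U_1&1&(0,m,0,c)
\end{array}
\]
In case $Q$ there is no variable $d$, and sums over $d$ are to be omitted. In case $P$, $\Ad(s)$ sends $E_\delta,E_3,E_2,E_1$ to $E_3,-E_\delta,E_2,-E_\alpha$. So in both cases $g\mapsto\varphi_{w(m,c,d)}(sg)$ is left $\cY$-invariant and has central character $\psi(m\,\cdot)$. For $m\in F^\times$ put
\[\Phi_m(g)=\sum_{x\in\cX(F)}\sum_{c,d\in F}\varphi_{w(m,c,d)}(sxg).\]

\begin{lemma}\label{lem:glue}
Let $\varphi_w$ be any functions which satisfy \eqref{eq:equiv}, vanish when $\Delta(w)=0$, and make \eqref{eq:Phi} converge absolutely and locally uniformly. Then $\Phi$ is left $G(F)$-invariant if and only if, in both cases, $\Phi_m$ is left $S(F)$-invariant for all $m<0$. When this holds, $\Phi$ is cuspidal and its Fourier coefficients along $N$ are the $\varphi_w$.
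\end{lemma}
\begin{proof}
Take the representatives $1$ and $\mm{0}{-1}{1}{0}u_0(x)$ for $\gamma$. Then $\Phi=\sum_w\varphi_w+\sum_m\Phi^P_m$, and the first sum is $P(F)$-invariant. In \eqref{eq:Phi} itself, the first sum is $\sum_m\Phi_m^Q$ and the second is $Q(F)$-invariant. The $\Phi_m$ are Fourier coefficients of $\Phi$ along $Z$, respectively $U_2Z_U$, for characters fixed by $S$, and $T(F)$ permutes them transitively. Since $P(F)$ and $Q(F)$ generate $G(F)$, the equivalence follows. The same two expansions give the last assertion.
\end{proof}

In both cases the preimage of $S(\A)$ in $\tG(\A)$ is $\Mp_2(\A)$. Let $\omega$ be the Weil representation of $\cH(\A)\rtimes\Mp_2(\A)$ with central character $\psi(m\,\cdot)$, acting on Schwartz functions $\eta$ on $\cX(\A)$. Let $\theta_\eta$ be the associated theta function. Unfolding gives
\begin{equation}\label{eq:FJ}
\int_{\cH(F)\backslash\cH(\A)}\Phi_m(uhg)\overline{\theta_\eta(uh)}\,du=\sum_{c,d}\int_{\cX(\A)}\varphi_{w(m,c,d)}(sxhg)\,\overline{\omega(h)\eta(x)}\,dx.
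\end{equation}
The theta functions are complete in the $\psi(m\,\cdot)$-part of $L^2(\cH(F)\backslash\cH(\A))$. Hence $\Phi_m$ is $S(F)$-invariant if and only if all the functions \eqref{eq:FJ} of $h\in\Mp_2(\A)$ are. By $K$-equivariance and density, it suffices to test this with $g_\infty$ in the connected center of the Levi subgroup, and with $\eta_\infty$ a product of weight vectors for the circle subgroup of $\Mp_2(\R)$.

\subsection{Hilbert modular forms}\label{subsec:Hilbert}
Let $\kappa=(\kappa_v)$ be an integral or half-integral weight with all $\kappa_v\ge1$. For $c>0$ put $\cW_{\kappa,c}(h)=j(h,i)^{-\kappa}e^{2\pi i\tr(c\cdot hi)}$. A holomorphic cusp form of weight $\kappa$ is a smooth function on $\SL_2(F)\backslash\Mp_2(\A)$ of the shape
\[f(h_fh_\infty)=\sum_{c>0}f_c(h_f)\cW_{\kappa,c}(h_\infty).\]
By Shimura \cite{Sh78,Sh87}, the classical Hilbert modular forms of weight $\kappa$ for a congruence group are spanned by those with coefficients in $L$, and slashing by $\SL_2(F)$ preserves the property of having coefficients in $L$. With strong approximation this gives the following.

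\begin{proposition}\label{prop:shimura}
If $f$ is a holomorphic cusp form of weight $\kappa$ and $\sigma\in\Aut(\C/L)$, then the functions $\sigma\circ f_c$ are the coefficients of a holomorphic cusp form of weight $\kappa$.
\end{proposition}

Put $a(y)=\diag(y^{1/2},y^{-1/2})$. By reduction theory there are a compact set $\Omega_1\subseteq\Mp_2(\A_f)$ and $y_0>0$ such that every $\SL_2(F)$-coset contains an element $h\mm{1}{x}{0}{1}a(y)k$ with $h\in\Omega_1$, $x\in F_\infty$, all $y_v\ge y_0$, and $k$ in the product of the circle subgroups. We need a form of Pollack's quantitative Sturm bound that is uniform in $\kappa$.

\begin{lemma}\label{lem:sturm}
There is a constant $A$, depending only on $F$, with the following property. Let $f$ be a holomorphic cusp form of weight $\kappa$. Let $Y\ge\max(2,\max_v\kappa_v)$ be an integer such that $f_c$ vanishes on $\Omega_1$ unless $c\in Y^{-1}\cO$. Then for all $c$ and $h$,
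\[c^{-\kappa/2}|f_c(h)|\le Y^A\sup\{c'^{-\kappa/2}|f_{c'}(h')|:\ h'\in\Omega_1,\ c'_v\le A(\kappa_v+\log Y)\text{ for all }v\}.\]
\end{lemma}
\begin{proof}
Put $\phi(t)=\prod_v(4\pi et_v/\kappa_v)^{\kappa_v/2}e^{-2\pi t_v}$. Each factor has maximum $1$, and is at most $2^{\kappa_v/2}e^{-\pi t_v}\le e^{-t_v}$ when $t_v\ge\kappa_v$. A constant multiple $f^*$ of $f$ satisfies
\[f^*\left(h\mm{1}{x}{0}{1}a(y)\right)=\sum_cc^{-\kappa/2}f_c(h)\phi(cy)\psi_\infty(cx).\]
Hence $c^{-\kappa/2}|f_c(h)|\le\sup|f^*|<\infty$ for all $c,h$. Now let $h\in\Omega_1$ and $y_v\ge y_0$. A unit cube contains $O(Y^{[F:\Q]})$ points of $Y^{-1}\cO$. So for a large constant $A_1$, the sum of $\phi(cy)$ over the $c$ outside the box $c_v\le A_1(\kappa_v+\log Y)$ is at most $\frac12$. These terms contribute at most $\frac12\sup|f^*|$, and the box contains $Y^{O(1)}$ terms.
\end{proof}

\section{Archimedean Whittaker functions}
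Throughout this section we work at a single real place. We construct the Whittaker functions, prove their uniqueness, and evaluate the archimedean factor of \eqref{eq:FJ}.

\subsection{The function $W_w$}
We use the Cartan involution $E_\gamma\mapsto-E_{-\gamma}$. The elements $t_1=\pm i(E_\delta-E_{-\delta})$ and $t_2=i(E_\alpha-E_{-\alpha})$ span a Cartan subalgebra of $\mathrm{Lie}(K)_\C$. We label its roots by their values on $(t_1,t_2)$. The roots $(\pm2,0)$ and $(0,\pm2)$ belong to $S_\delta$ and $S_\alpha$, and are noncompact. The others are $(\pm1,\pm1)$ and $(\pm1,\pm3)$. Their root vectors lie in $\g_{-1}\oplus\g_1$, with both components nonzero. Choose the sign of $t_1$ so that $K_1$ has the roots $\pm(1,3)$. Then $K_2$ has the roots $\pm(1,-1)$.

The long roots generate a subgroup $G'\simeq\SL_3(\C)$. Choose $\mathbf c\in G'$ conjugating $S_\delta(\C)$ to $K_{1,\C}$. It conjugates the centralizer $S_\alpha(\C)$ to $K_{2,\C}$, so we may view $\Vm$ as a representation of $S_\delta\times S_\alpha$. Let $v_-\in V_{2\ell+n}$ be a lowest weight vector for $S_\delta$.

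Let $P^-=MN^-$ be opposite to $P$. On the big cell of $G(\C)$ define
\[\cF_w(u\mu u^-)=e^{2\pi i\langle w,u\rangle}\tau(\mu)^{-1}.\]
This holomorphic function is two-valued if $\ell\notin\Z$. For $g\in\tG(\R)$ set
\begin{equation}\label{eq:penrose}
W_w(g)=\int u_\delta(z)v_-\otimes\cF_w(g\,\mathbf c\,u_\delta(z))\,dz\ \in\ \mathrm{Hom}(V_n,\Vm).
\end{equation}
Since $2k_0=(2\ell+n)+2$, the integrand is an equivariantly defined one-form on the projective line $\mathbf cS_\delta P^-/P^-$. We now specify the path.

The map $gP^-\mapsto\C\Ad(g)E_{-\delta}$ identifies this line with the conic of nilpotent lines in $\mathrm{Lie}(K_1)_\C$. The conic is parametrized by $\frac12(t_1+t_2)+te_1+t^{-1}\overline{e_1}$, for a suitable root vector $e_1$ of the root $(1,3)$. Reading off the components in $\g_{-2}$ and $\g_{-1}$, one sees that the points $t\ne0,\infty$ lie in the big cell, with $N/Z$-component $i(t\mathbf r+t^{-1}\overline{\mathbf r})$. Here $\mathbf r\in\g_{1,\C}$ is a nonzero vector of $t_2$-weight $3$. So for $g=u\mu\in P(\R)^0$, the exponential factor of the integrand is
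\[e^{2\pi i\langle w,u\rangle}e^{-2\pi(t\zeta+\overline\zeta/t)},\qquad\zeta=\zeta_w(\mu):=\langle w\cdot\mu,\mathbf r\rangle.\]
When $\zeta\ne0$, we integrate from $0$ to $\infty$ along the ray $t\zeta>0$. For general $g$ we transport this path by $K$. The integrand decays exponentially at both ends, so we may differentiate under the integral in $g$ and in $w$.

The number $|\zeta|$ is a constant times $|(w\cdot\mu)(i)|$. If $w\ge0$, factoring into real linear forms gives $|\zeta|\asymp\|w\cdot\mu\|$. Then $W_w$ is defined on all of the simply connected group $\tG(\R)$. If $\ell\notin\Z$ it is defined up to sign, and we choose the sign continuously in $w$ on each of the contractible sets $\{w\geq0,\ \pm a>0\}$ and $\{w\geq0,\ a=0,\ \pm b>0\}$.

\begin{proposition}\label{prop:W}
For $w\ge0$, the function $W_w$ is $K$-equivariant, is killed by $D$, and has an infinitesimal character independent of $w$. For $\mu\in M(\R)$ and any lift $\widetilde\mu$,
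\begin{equation}\label{eq:Wequiv}
W_w(\widetilde\mu g)=\varepsilon\,W_{w\cdot\mu}(g)\,\tau(\mu)^{-1},
\end{equation}
where $\varepsilon^4=1$ and $\varepsilon$ is independent of $g$. There is a number $n_0$ such that, for $\mu\in M(\R)^0$ and $v\in V_n$,
\begin{equation}\label{eq:bessel}
K_0(4\pi|\zeta|)\,\|\tau(\mu)^{-1}v\|\ll\|W_w(\mu)v\|\ll K_{n_0}(4\pi|\zeta|)\,\|\tau(\mu)^{-1}v\|.
\end{equation}
Every derivative of $W_w$ in $w$, or on the right in $g$, is bounded at $\mu$ by $e^{-|\zeta|}$ times a polynomial in $\|\mu^{\pm1}\|$ and $\|w\|^{\pm1}$.
\end{proposition}
\begin{proof}
The $K$-equivariance is a change of variable in \eqref{eq:penrose}. The identity $\cF_w(\mu g)=\cF_{w\cdot\mu}(g)\tau(\mu)^{-1}$ gives \eqref{eq:Wequiv}, with $\varepsilon$ recording the branch and the orientation.

Under right differentiation $\cF_w$ generates a quotient of a generalized Verma module, which gives the infinitesimal character. In particular $\g_{-1}$ kills $\cF_w$. At $z=0$, the derivative of the integrand along $\Ad(\mathbf c)^{-1}\mathfrak p=\g_{-1}\oplus\g_1$ therefore lies in $v_-\otimes\g_{-1}\otimes\mathrm{End}(V_n)$, where we dualize by the Killing form. This is a lowest weight space for $V_{2\ell+n+1}$. By equivariance the derivative lies in the $V_{2\ell+n+1}$-part for every $z$, so $DW_w=0$.

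Since $\mathbf cu_\delta(z)\in G'$, its $M$-component lies in the torus $G'\cap M$, whose Lie algebra is $\C H_\delta+\C t_2$. Thus it acts diagonally in the $t_2$-eigenbasis of $V_n$. This is also the weight basis for $K_2$, because $\mathbf c\in G'$. Let $\mathrm{pr}_j$ be the projections onto this basis, and let $x_i$ be a weight basis of $V_{2\ell+n}$ for $K_1$. For $t\neq0,\infty$, all the coordinates of $u_\delta(z)v_-$ in the basis $x_i$ are nonzero. The group $\exp(\C t_2)$ lies in both $M_\C$ and $K_\C$, and it scales $t$. So apart from the exponential, each component of the integrand is a nonzero monomial $t^{n_{ij}}dt/t$, with $n_{ij}$ real. Integrating,
\begin{equation}\label{eq:explicit}
W_w(\mu)=\sum_{i,j}\gamma_{ij}\,(|\zeta|/\zeta)^{n_{ij}}K_{n_{ij}}(4\pi|\zeta|)\ x_i\otimes\mathrm{pr}_j\,\tau(\mu)^{-1},\qquad\gamma_{ij}\ne0.
\end{equation}
The estimates follow from this formula.
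\end{proof}

Formulas \eqref{eq:bessel} and \eqref{eq:explicit} also hold locally for any real $w$, wherever $\zeta\neq0$.

\subsection{Uniqueness}
\begin{proposition}\label{prop:unique}
Let $w\ne0$ be real. Let $\varphi:\tG(\R)\to\Vm$ be smooth, bounded, $K$-equivariant and killed by $D$, with $\varphi(ug)=e^{2\pi i\langle w,u\rangle}\varphi(g)$. If $w>0$, then $\varphi=W_wv$ for a unique $v\in V_n$. Otherwise $\varphi=0$.
\end{proposition}
\begin{proof}
Let $\varphi_i$, $0\le i\le2\ell+n$, be the $V_n$-valued weight components of $\varphi$ for $K_1$. The equation $D\varphi=0$ says that $Y\varphi_i$ is a nonzero multiple of $Y'\varphi_{i+1}$, where $Y,Y'$ are root vectors for any of the pairs
\[(2,0),(1,-3);\qquad(-1,3),(-2,0);\qquad(0,2),(-1,-1);\qquad(1,1),(0,-2).\]
Restrict to $M(\R)^0$. A root vector for $(\pm2,0)$ is a nonzero multiple of $H_\delta$ modulo $E_\delta$ and $t_1$. A noncompact root vector in $\g_{-1}\oplus\g_1$ is the sum of a nonzero vector of $\g_{1,\C}$ and a compact root vector, both of the same $t_2$-weight. So the first two pairs give
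\begin{equation}\label{eq:radial}
H_\delta\varphi_i=c_1\varphi_i+c_2\overline\zeta\varphi_{i+1},\qquad H_\delta\varphi_{i+1}=c_3\varphi_{i+1}+c_4\zeta\varphi_i
\end{equation}
on each weight space of $K_2$, for constants with $c_2c_4\ne0$.

The other two pairs express $Y_{(0,2)}\varphi_i$ and $Y_{(0,-2)}\varphi_{i+1}$ linearly in $\varphi$. The two missing derivatives, of the extreme components, are obtained where $\zeta\ne0$ by solving \eqref{eq:radial} for those components and using that $H_\delta$ commutes with $S_\alpha$. Thus on $\{\zeta\ne0\}$ all first derivatives of $\varphi$ are linear in $\varphi$, and a solution on a connected open set is determined by its value at one point.

Consider a ray $\delta^\vee(t)\mu$, $t>0$, on which $\zeta\ne0$, and a weight of $K_2$. The pair $(\varphi_0,\varphi_1)$ determines the other $\varphi_i$, and it solves a $2\times2$ system whose Wronskian is a power of $t$. By \eqref{eq:explicit} one nonzero solution decays exponentially, so every bounded solution is a multiple of that one. Hence $\varphi=W_wv$ on the ray for some $v$. The equality extends to any simply connected open set of $\{\zeta\neq0\}$ containing the ray, and to the whole group if $w\ge0$.

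If $w$ has a non-real root, we can approach a zero of $\zeta$, and \eqref{eq:bessel} forces $v=0$. If $w\ge0$ has a repeated root, we may assume that $w=(0,b,0,0)$ or $(0,0,0,d)$. These are fixed by the cocharacters $\mu_t$ with $(\alpha,\beta)(\mu_t)=(t^{-1},t^2)$ and $(t,1)$ respectively. In both cases $\|\tau(\mu_t)^{-1}v\|\gg t^{\ell+1}\|v\|$ as $t\to\infty$, so again $v=0$. Finally, $v$ is unique by \eqref{eq:bessel}.
\end{proof}

The group $M(\R)^0$ is transitive on $\{w>0\}$. So for $n=0$ our $W_w$ agree with the functions of \cite{QDS,LP}, up to signs and one overall constant.

\subsection{The Casimir operators}
Fix $m<0$ and one of the two cases. Let $\varphi$ be a function on the group which is left $\cY$-invariant, has central character $\psi(m\,\cdot)$, and in case $Q$ is left $Z_U$-invariant. We let $Y\in\mathrm{Lie}(S)$ act by
\begin{equation}\label{eq:action}
(Y\cdot\varphi)(g)=\tfrac{d}{dt}\big|_{t=0}\,\varphi(e^{-tY}g)+\big[d\omega(Y)_x\,\varphi(xg)\big]_{x=0}.
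\end{equation}
This is a representation by left differential operators, commuting with left translation by $\cH$. The map sending $\varphi$ to $h\mapsto\int\varphi(xhg)\overline{\omega(h)\eta(x)}\,dx$ intertwines it with the left regular representation of $\Mp_2(\R)$. Write $\mathbf e,\mathbf h,\mathbf f$ for the action of the standard basis, and $\mathbf\Omega=\mathbf h^2+2\mathbf h+4\mathbf f\mathbf e$ for the Casimir operator. Its eigenvalue on $\cW_{\kappa,c}$ is $\kappa(\kappa-2)$.

On functions of $(c,d)$ whose values are linear maps out of $V_n$, let $\se,\sh,\sff$ act by composition on the right. Define
\begin{align*}
\text{case }P:\quad&\Lambda_0=3k_0-2+\tfrac{\sh}2,&&\Lambda=\Lambda_0+3d\partial_d,&&\cG=\Lambda(\Lambda-2)+\tfrac{4c}{3m}(c\partial_d-\se)^2+4c\,\sff\partial_d;\\
\text{case }Q:\quad&\Lambda_0=k_0-\tfrac12+\tfrac{\sh}2,&&\Lambda=\Lambda_0,&&\cG=\Lambda(\Lambda-2)+\tfrac cm\se^2.
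\end{align*}

\begin{proposition}\label{prop:casimir}
On the family of functions $g\mapsto W_{w(m,c,d)}(sg)$ one has
\[\mathbf e=-2\pi ic,\qquad\mathbf h=-(\Lambda+2c\partial_c),\qquad\mathbf\Omega=\cG.\]
\end{proposition}
\begin{proof}
By \eqref{eq:penrose} it suffices to prove this for $\cF_w(s\,\cdot)$. The operators $\Lambda$ and $\cG$ are unchanged by a common scaling of $(m,c,d)$, so we absorb $2\pi i$ into these variables.

\emph{Case $P$.} A holomorphic function with our left equivariance, and with the right $P^-$-equivariance of $\cF_w$, is determined by its values on the elements $u_0(x)u_1(y)$. On these values \eqref{eq:action} becomes $d\omega+\tau$. From the brackets of the $E_i$ one finds
\[\mathbf e=-x\partial_y+3my^2+\se,\qquad\mathbf h=3x\partial_x+y\partial_y+2+\sh,\qquad\mathbf f=-3y\partial_x-\tfrac1{3m}\partial_y^2+\sff,\]
where for the moment the matrices act on the left. We have
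\[su_0(x)u_1(y)=u_\alpha(-y)\,u_0(-1/x)\,\beta^\vee(1/x)\,u_{-\beta}(1/x).\]
So the function to be considered is
\begin{equation}\label{eq:Psi}
\Psi=\Psi_0\,\mathsf T,\qquad\Psi_0=x^{-k_0}\exp\big((my^3+cy-d)/x\big),\qquad\mathsf T=x^{-\sh/2}\exp(y\se).
\end{equation}
The conjugation $\mathsf T^{-1}(\cdot)\mathsf T$ sends $\partial_y,\ x\partial_x,\ \se,\ \sh,\ \sff$ to
\[\partial_y+\se,\qquad x\partial_x-\tfrac{\sh}2-y\se,\qquad x\se,\qquad\sh+2y\se,\qquad x^{-1}(\sff-y\sh-y^2\se).\]
Substitute these, and use $\partial_c\Psi_0=(y/x)\Psi_0$ and $\partial_d\Psi_0=-\Psi_0/x$. The terms in $y^4/x^2$ and $y^2\se/x$ cancel. With the matrices now acting on the right, what remains is
\begin{equation}\label{eq:efh}
\mathbf e\Psi=-c\Psi,\qquad\mathbf h\Psi=-(\Lambda+2c\partial_c)\Psi,\qquad\mathbf f\Psi=\Big((\Lambda+c\partial_c)\partial_c-\tfrac1{3m}(c\partial_d-\se)^2-\sff\partial_d\Big)\Psi.
\end{equation}
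In $\mathbf\Omega\Psi$ all derivatives in $c$ cancel, leaving $\cG\Psi$.

\emph{Case $Q$.} In the coordinate $u_\alpha(y)$, the standard basis acts in $\omega$ by $my^2$, $y\partial_y+\frac12$ and $-\frac1{4m}\partial_y^2$. The formulas for $\mathbf e$ and $\mathbf h$ then follow from the left equivariance of $\cF_w$ under $U_\beta$ and $\beta^\vee$. If $\cF$ has the right $P^-$-equivariance of $\cF_w$, then $(\mathbf h\cF)(1)=-\Lambda\cF(1)$ and $(\mathbf f\cF)(1)=-\frac1{4m}\se^2\cF(1)$. Hence $(\mathbf\Omega\cF_w)(1)=\cG$. Now $\mathbf\Omega\cF_w$ transforms under $N$ by the same character as $\cF_w$, so it is determined by this value.
\end{proof}

\subsection{Eigenpolynomials}
The monomial $d^jv_i^\vee$ is an eigenvector of $\Lambda$, with eigenvalue
\[\kappa=3\ell+n+1+i+3j\quad(\text{case }P),\qquad\kappa=\ell+\tfrac12+i\quad(\text{case }Q,\ j=0).\]
Thus $\kappa\ge1$, and $\kappa(\kappa-2)$ determines $\kappa$. The operator $\cG-\Lambda(\Lambda-2)$ strictly lowers the $\Lambda$-degree and commutes with $\Lambda+2c\partial_c$. So $\cG$ has a unique eigenvector
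\[p_{ij}(c,d)=d^jv_i^\vee+(\text{terms of lower $\Lambda$-degree}).\]
Its eigenvalue is $\kappa(\kappa-2)$, and its coordinates lie in $\Q[m^{-1},c,d]$. Let $\cP_\kappa$ be the complex span of the $p_{ij}$ of degree $\kappa$. Every $p\in\cP_\kappa$ satisfies
\begin{equation}\label{eq:homog}
c^{-\kappa/2}\,p(c,c^{3/2}d)=p(1,d)\,c^{-\Lambda_0/2}.
\end{equation}
For fixed $c$, the $p_{ij}$ are a basis of the $V_n^\vee$-valued polynomials in $d$ (of $V_n^\vee$, in case $Q$). Let $\Pi_\kappa$ denote the projections to the eigenspaces of $\cG$.

In case $P$ and for $c>0$, we have $w(m,c,d)\ge0$ exactly when $|d|\le R:=(-4c^3/27m)^{1/2}$. Put $\|I\|_t=\max_{j\le t}\sup_{|d|\le R}\|(R\partial_d)^jI\|$.

\begin{lemma}\label{lem:expand}
In case $P$, the $\Pi_\kappa$ extend continuously to smooth functions $I:[-R,R]\to V_n^\vee$, and $I=\sum_\kappa\Pi_\kappa I$. There is an integer $A=A(\ell,n)$ such that for all integers $t\ge0$,
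\[\|\Pi_\kappa I\|_0\ll_t(|c/m|+|m/c|)^A\,\kappa^{A-t}\,\|I\|_{t+A}.\]
\end{lemma}
\begin{proof}
By density it suffices to prove the bound for polynomials. Rescaling $d$ and conjugating by a power of $|c/m|^{\sh}$ reduces us to one fixed pair $(m,c_0)$.

Suppose first that $n=0$. With $u=d/R$,
\[\cG=(3\ell+1)(3\ell-1)-9\big((1-u^2)\partial_u^2-(2\ell+1)u\partial_u\big).\]
This operator is symmetric for the weight $(1-u^2)^{\ell-1/2}$, and its eigenfunctions are the Gegenbauer polynomials. Apply it repeatedly and use Markov's inequality. One finds that the $j$th term in the expansion of $I$, together with any fixed number of its derivatives, is $O_t((1+j)^{A-t}\|I\|_{t+A})$.

For general $n$, let $\Psi_1$ be the function \eqref{eq:Psi} for the weight $(\ell,0)$, times the identity of $V_n$. Then $\Psi=\mathcal D\Psi_1$, where
\[\mathcal DI=I\circ\exp(\se\partial_c)\circ\diag\big((-\partial_d)^i\big)_{0\le i\le n}\]
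and the derivatives act on $I$. A differential operator in $(c,d)$ which kills all the functions $e^{(cy-d)/x}$ is zero. This has two consequences. First, the negatives of the operators \eqref{eq:efh} for the weight $(\ell,0)$ make the scalar functions of $(c,d)$ an $\mathfrak{sl}_2$-module. Second, if $\cG'$ is the Casimir operator of the tensor product of this module with $V_n^\vee$, then $\cG\mathcal D=\mathcal D\cG'$, because both send $\Psi_1$ to $\mathbf\Omega\Psi$.

Taking antiderivatives, write $I=\mathcal DJ$ with $J$ independent of $c$. For $c$ near $c_0$, expand $J=\sum_jJ_j$ in Gegenbauer polynomials in $d/R(c)$, and put $I_j=\mathcal DJ_j|_{c=c_0}$. Then $I=\sum I_j$, and the $I_j$ obey the bound found for $n=0$, with a larger $A$.

By \cite[Theorem 5.1]{Kos}, if the Casimir acts on a module by $\kappa'(\kappa'-2)$, then on the tensor product with $V_n^\vee$ it is killed by the polynomial whose roots are the numbers $\kappa(\kappa-2)$ with $\kappa=\kappa'-n,\kappa'-n+2,\dots,\kappa'+n$. Apply this with $\kappa'=3\ell+1+3j$. It shows that $\Pi_\kappa I_j=0$ unless $\kappa=3j+O(1)$. By Lagrange interpolation, $\Pi_\kappa I_j$ is obtained from $I_j$ by a polynomial in $\cG$ of degree at most $n$, with coefficients $O((1+j)^{2n})$. The bound follows.
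\end{proof}

\subsection{The theta components of $W_w$}
Let $\eta$ be a Schwartz function on $\cX(\R)$ and $\lambda$ a linear form on $\Vm$, both weight vectors for the circle subgroup of $\Mp_2(\R)$. Let $g$ lie in the connected center of the Levi subgroup. For $w(m,c,d)\ge0$ put
\[I(h;c,d)=\int_{\cX(\R)}\lambda\circ W_{w(m,c,d)}(sxhg)\ \overline{\omega(h)\eta(x)}\,dx\ \in V_n^\vee.\]
Write $X_+$ for the weight raising operator on $\Mp_2(\R)$.

\begin{proposition}\label{prop:local}
There are $p_\kappa\in\cP_\kappa$, almost all zero, and integers $j_\kappa\ge0$, such that for $c>0$
\[I(h;c,d)=\sum_\kappa(X_+^{j_\kappa}\cW_{\kappa,c})(h)\,p_\kappa(c,d).\]
For each $\kappa$, the polynomials $p_\kappa$ obtained as $\eta,\lambda,g$ vary span $\cP_\kappa$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:W}, $I$ and its derivatives have moderate growth in $h$ and are continuous up to the boundary of the region $w(m,c,d)\ge0$, including at $c=0$. Expand $I=\sum_pJ_p(h,c)\,p(c,d)$ over the basis $p=p_{ij}$, and let $\kappa$ be the degree of $p$. By Proposition \ref{prop:casimir} and \eqref{eq:homog}, $J_p(\cdot,c)$ is a Whittaker function for $e^{2\pi icx}$ with Casimir eigenvalue $\kappa(\kappa-2)$, and
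\[J_p(h,c)=c^{-\kappa/2}J_p(a(c)h,1).\]
It has moderate growth, and its weight $\kappa_1$ is independent of $p$.

We claim that $J_p(1,c)$ is bounded as $c\to0$. Each monomial is a combination of the $p_{ij}$ with coefficients polynomial in $c$. This proves the claim in case $Q$. In case $P$ it handles the Taylor polynomial of $I(1;c,d)$ in $d$, of any degree $t-1$. The remainder has norm $\|\cdot\|_A=O(R^t)$, and for large $t$ this outweighs the negative powers of $c$ in Lemma \ref{lem:expand} and \eqref{eq:homog}.

Thus $J_p(a(y),1)=O(y^{\kappa/2})$ as $y\to0$. As $\kappa\ge1$, the only such solutions of Whittaker's equation are the multiples of
\[y^{\kappa/2}e^{-2\pi y}\,{}_1F_1\big(\tfrac{\kappa-\kappa_1}2;\kappa;4\pi y\big).\]
This has moderate growth only if $\kappa_1=\kappa+2j$ with $j\in\Z_{\ge0}$, and it is then a multiple of $X_+^j\cW_{\kappa,1}$. This proves the formula.

Suppose that a linear form on $\cP_\kappa$ kills every $p_\kappa$. Composing it with $\Pi_\kappa$ at $c=1$ gives a $V_n$-valued distribution $\Theta$ on $[-R,R]$ which kills every $I(h;1,\cdot)$. By the density of the $\eta$ and the Iwasawa decomposition, $\int W_{(m,0,1,d)}(g)\Theta(d)=0$ for all $g\in\tG(\R)$. Replacing $g$ by $u_0(t)g$ shows that the distribution $W_{(m,0,1,d)}(g)\Theta(d)$ has zero Fourier transform. Since $W_w(g)$ is injective, $\Theta=0$. In case $Q$, $\Theta$ is a vector and injectivity alone suffices.
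\end{proof}

\section{Modular forms}
We return to the global setting and prove the two theorems of the introduction.

\subsection{Systems of coefficients}\label{subsec:systems}
For $w\in W(F)$ with $w>0$, let $W_w$ be the tensor product of the local functions. A \emph{system} of weight $(\ell,n)$ and level $K'$ is a family of functions $C_w:\tG(\A_f)/K'\to V_n$, indexed by these $w$, such that
\[\varphi_w(g_fg_\infty)=W_w(g_\infty)C_w(g_f)\]
is well defined on $\tG(\A)$ and satisfies \eqref{eq:equiv}. We set $C_w=0$ for all other $w$. By \eqref{eq:Wequiv}, the conditions \eqref{eq:equiv} read
\begin{equation}\label{eq:Cequiv}
C_w(ug)=\psi(\langle w,u\rangle)C_w(g),\qquad C_w(\gamma_fg)=\varepsilon\,\tau(\gamma)C_{w\cdot\gamma}(g),
\end{equation}
with fourth roots of unity $\varepsilon$ that do not depend on the system. By Proposition \ref{prop:unique}, each $\varphi\in S_{\ell,n}(K')$ gives a system. These $C_w$ are its \emph{Fourier coefficients}. They are defined over $L$ if all their values have coordinates in $L$ in the monomial basis.

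Let $\den(g)$ be the least positive integer clearing the denominators of $\Ad(g)^{\pm1}$. Right $K'$-invariance restricts the support of a system in two ways.
\begin{itemize}
\item If $C_w(g)\ne0$, then $\den(g)w$ lies in a fixed lattice.
\item If $g$ lies in a fixed compact set and $C_{w(m,c,d)}(sxg)\ne0$, then $mx$ lies in a fixed compact subset of $\cX(\A_f)$. Indeed, $\psi(m[x,y])=1$ for all $y$ in a fixed open subgroup of $\cY(\A_f)$.
\end{itemize}
A system has \emph{polynomial growth} if $\|C_w(g)\|\ll(\den(g)(1+\|w\|))^A$ for some $A$.

Choose one of the two cases, $m<0$ in $F$, $g\in\tG(\A_f)$, a Schwartz function $\eta$ on $\cX(\A_f)$, and $p\in\cP_\kappa:=\bigotimes_v\cP_{\kappa_v}$. For $c>0$ and $h\in\Mp_2(\A_f)$ put
\begin{equation}\label{eq:moment}
f_c(h)=\sum_{d\in F}\int_{\cX(\A_f)}p(c,d)\,C_{w(m,c,d)}(sxhg)\,\overline{\omega(h)\eta(x)}\,dx.
\end{equation}
This is a finite sum. The system is \emph{symmetric} if, for all these choices, the $f_c$ are the coefficients of a holomorphic cusp form of weight $\kappa$.

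\subsection{A converse theorem}
\begin{proposition}\label{prop:converse}
A system consists of the Fourier coefficients of an element of $S_{\ell,n}(K')$ if and only if it is symmetric and has polynomial growth.
\end{proposition}
\begin{proof}
A cusp form is bounded, so its coefficients have polynomial growth by \eqref{eq:bessel}, applied with $w\cdot\mu$ equal to a fixed form. We may therefore start from any system of polynomial growth.

We first show that \eqref{eq:Phi} converges. Let $\|g\|\geq2$ be a height on $G(\A)$. The term indexed by $(\gamma,w)$ transforms under $Z_U(\A)$ by a character $\xi\in F^2$, and $\xi$ determines the coset of $\gamma$. Use the representatives from the proof of Lemma \ref{lem:glue}, with $\gamma=1$ when $\xi=0$. In a nonzero term the denominator of $\xi$ is $\|g\|^{O(1)}$. The height of $\gamma$ and the denominator of $w$ are then $(\|g\|(1+\|\xi\|))^{O(1)}$.

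Write $\gamma_\infty g_\infty=u\mu k$ with $\mu\in B\cap M$. The leading coefficient of $w\cdot\mu$ has the size of $\xi\circ\Ad(q)$, where $g_\infty\in qK$ and $q\in Q(F_\infty)$. This bounds $\xi$, and then $w$:
\[1+\|\xi\|+\|w\|\ll\big(\|g\|(1+\|w\cdot\mu\|)\big)^{O(1)}.\]
By Proposition \ref{prop:W} the term decays exponentially in $\|w\cdot\mu\|$, up to factors polynomial in $\|g\|$, $\|\xi\|$ and $\|w\|$. So the series and its derivatives converge absolutely and locally uniformly. The sum $\Phi$ has moderate growth, has an infinitesimal character, and is killed by $D$.

By Lemma \ref{lem:glue}, it remains to show that symmetry is equivalent to the $\SL_2(F)$-invariance of the functions \eqref{eq:FJ}. Let $f^p$ be the convergent series with coefficients \eqref{eq:moment}. By Proposition \ref{prop:local}, the components of \eqref{eq:FJ} are finite sums $\sum_\kappa X_+^{j_\kappa}f^{p_\kappa}$. If the system is symmetric, these are invariant. Conversely, suppose that they are invariant. The Casimir operators at the real places separate the different $\kappa$, and the lowering operators recover a nonzero multiple of $f^{p_\kappa}$ from $X_+^{j_\kappa}f^{p_\kappa}$. So each $f^{p_\kappa}$ is invariant. As the $p_\kappa$ span $\cP_\kappa$, the system is symmetric.
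\end{proof}

\begin{remark}
The preprint \cite{Nar} asserts that $\Phi^P_m$ lies in the continuous spectrum of the Jacobi group, on the basis of a computation that assumes a separation of variables. Our result disagrees with that assertion. One can see directly that \eqref{eq:FJ} is cuspidal: its constant term is the sum of the terms with $c=0$, and $mz^3+d$ never has three distinct real roots.
\end{remark}

\subsection{Automatic convergence}
Fix a symmetric system. In this subsection the implied constants depend only on $F$, the weight and the level.

We consider \emph{pairs} $(w,g)$ with $C_w(g)\ne0$, and call $(w,g)$ and $(w\cdot\gamma,\gamma_f^{-1}g)$ equivalent for $\gamma\in M(F)$. Fix a real form $w_0>0$. The \emph{size} of a pair is the maximum of $\|\tau(\mu)^{-1}C_w(g)\|$ over the finitely many $\mu\in M(F_\infty)$ with $w\cdot\mu=w_0$. Equivalent pairs have the same size, by \eqref{eq:Cequiv}.

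Let $t\in T(\A_f)$ be the torus part of an Iwasawa decomposition of $g$, and put
\[\mathsf H(w,g)=\Nm(\hs(w))\,|\beta_2(t)|^{-2},\qquad\mathsf D(w,g)=\Nm(\Delta(w))\,|\delta(t)|^{-2}.\]
Then $\mathsf D$ is constant on equivalence classes, and $\mathsf H$ is invariant under $(B\cap M)(F)$. Both are $\gg1$, by the support condition. Let $\mathsf H_0$ be the infimum of $\mathsf H$ over the class. The Hessian of $w$ is a definite binary quadratic form of discriminant $-3\Delta(w)$, so Minkowski's theorem gives $\mathsf H_0\ll\mathsf D^{1/2}$. Define the \emph{complexity} of the pair to be $\mathsf X=\max(\mathsf H_0,\mathsf D^{1/3})$. We have
\begin{equation}\label{eq:cx}
\mathsf X\ll\mathsf D^{1/2}\quad\text{always},\qquad\mathsf X\ll\mathsf H\quad\text{if }a\ne0.
\end{equation}
The second bound follows from \eqref{eq:syz}, the identity $3\beta_2=\delta+\beta_3$, and the support condition $\Nm(a)|\beta_3(t)|^{-1}\gg1$.

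Let $\cB(X)$ be the supremum of the sizes of the pairs of complexity at most $X$, where $X\ge2$. We say that an element of $F$, or a tuple of such, is \emph{polynomially bounded} if its archimedean absolute values and its denominator are at most $X^{O(1)}$. This property is preserved by the field operations. If $w$ is polynomially bounded, the size of $(w,g)$ and $\|C_w(g)\|$ agree up to a factor $X^{O(1)}$.

\begin{lemma}\label{lem:reduce}
There is a compact set $\Omega\subseteq\tG(\A_f)$ such that every pair of complexity at most $X$ is equivalent to a pair $(w,g)$ with $g\in\Omega$, with $w$ polynomially bounded, with the first nonzero coefficient of $w$ totally negative, and with
\[\Nm\hs(w)\ll X,\qquad(\Nm\hs(w))^2\ll\Nm\Delta(w).\]
In particular $\cB(X)$ is finite.
\end{lemma}
\begin{proof}
Start from a pair in the class with $\mathsf H\le2\mathsf H_0$. Since $G(\A_f)$ is $B(F)$ times a compact set, we can use $(B\cap M)(F)$ to move $g$ into $N(F)_f\,\Omega$ for a fixed compact set $\Omega$, and to fix the sign. Left translation of $g$ by $N(\A_f)$ changes neither the size nor $\mathsf H$ nor $\mathsf D$, and we include it in the equivalence relation. So we may take $g\in\Omega$, and we may assume that $\Omega$ is stable under $B(\widehat\cO)$. Now $w$ lies in a fixed lattice, the two inequalities hold, and $\Nm\Delta(w)\ll X^3$.

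The characters $\beta_2$ and $\delta$ are independent. So by totally positive units in $T$ we can make the conjugates of $\hs(w)$ comparable to one another, and likewise those of $\Delta(w)$. Then $a$ is polynomially bounded, by \eqref{eq:syz}. Using $U_\alpha(\cO)$, make $b/a$ bounded if $a\ne0$, and $c/b$ bounded if $a=0$. The remaining coefficients are then controlled by $\hs(w)$ and $\Delta(w)$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $g$ lie in a fixed compact set, and let $m<0$, $c>0$ and $\kappa$ be polynomially bounded. For $p\in\cP_\kappa$ and $x\in\cX(\A_f)$,
\[\Big|\sum_dp(c,d)\,C_{w(m,c,d)}(sxg)\Big|\le X^{O(1)}\,\|p(c,\cdot)\|_0\ \cB'.\]
Here $\|\cdot\|_0$ is the supremum over the $d\in F_\infty$ with $w(m,c,d)\geq0$, and $\cB'$ is the largest size of a pair $(w(m,c',d'),sx'hg)$ with $h\in\Omega_1$, $x'\in\cX(\A_f)$ and $c'_v\ll\kappa_v+\log X$ for all $v$.
\end{lemma}
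\begin{proof}
As a function of $x$, the sum is invariant under a fixed compact open subgroup $\cX_0$. So it equals $f_c(1)$ in \eqref{eq:moment}, with $\eta$ the normalized characteristic function of $x\cX_0$. The $L^2$-norm of $\eta$ is $O(1)$.

For $h\in\Omega_1$, the integrand defining $f_{c'}(h)$ is supported on those $x'$ for which $mx'$ lies in a fixed compact set. This set has volume $X^{O(1)}$. On it the denominators of the $sx'hg$ divide one integer of size $X^{O(1)}$, and hence so do those of the contributing $c'$ and $d'$. Thus Lemma \ref{lem:sturm} applies with $Y=X^{O(1)}$.

For the $c'$ which occur there, $f_{c'}(h)$ involves $X^{O(1)}$ values of $d'$, all polynomially bounded. Since $\omega(h)$ is unitary, the Cauchy--Schwarz inequality gives $|f_{c'}(h)|\le X^{O(1)}\|p(c',\cdot)\|_0\,\cB'$. Finally, \eqref{eq:homog} gives $(c/c')^{\kappa/2}\|p(c',\cdot)\|_0\le X^{O(1)}\|p(c,\cdot)\|_0$, uniformly in $\kappa$.
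\end{proof}

\begin{proposition}\label{prop:rec}
There are constants $A$ and $X_0$ such that $\cB(X)\le X^A\cB(X^{4/5})$ for all $X\ge X_0$.
\end{proposition}
\begin{proof}
Let $(w,g)$ be as in Lemma \ref{lem:reduce}, with $w=(a,b,c,d_0)$ and $\hs=\hs(w)$. We must bound $\|C_w(g)\|$.

\emph{Suppose $a=0$.} Translating by $U_\alpha(F)$, we replace the pair by $((0,m,0,c_1),xg)$, where $m=b$ and $\Nm(m)\ll X^{1/2}$. In case $Q$ the eigenpolynomials form a unitriangular basis of $V_n^\vee$ with polynomially bounded entries. So Lemma \ref{lem:step} gives $\|C_w(g)\|\le X^{O(1)}\cB'$. The pairs occurring in $\cB'$ have
\[\mathsf D\asymp\Nm(m^3c')\ll X^{3/2}(\log X)^{[F:\Q]}.\]
By \eqref{eq:cx}, their complexity is at most $X^{4/5}$ for large $X$.

\emph{Suppose $a\ne0$.} For $\vartheta\in F_\infty$ put
\[E(\vartheta)=\sum_d\psi_\infty(d\vartheta)\,C_{(a,b,c,d)}(g),\qquad E^*=\sup_\vartheta\|E(\vartheta)\|.\]
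The sum has $X^{O(1)}$ terms, and each has norm at most $E^*$. So it suffices to bound $E^*$.

At the place $v$, the variable $d$ lies in an interval of half-length $R_v=2\hs_v^{3/2}/27a_v^2$. By \eqref{eq:syz} and Lemma \ref{lem:reduce}, $\prod_vR_v\gg\Nm\Delta(w)/(\Nm\hs)^{3/2}\gg1$. Minkowski's theorem therefore gives, for each $\vartheta$, a nonzero $q\in\cO$ and $z\in q^{-1}\cO$ with
\[\vartheta=z+\epsilon,\qquad|q_v|\ll R_v^{1/2},\qquad|\epsilon_v|\ll\frac1{|q_v|R_v^{1/2}}.\]
Put $\rho_v=R_v^{1/2}/|q_v|$. Then $1\ll\rho_v\le X^{O(1)}$ and $R_v|\epsilon_v|\ll\rho_v$.

We first absorb $z$ into the group variable. By \eqref{eq:Cequiv},
\[\psi_\infty(dz)\,C_{(a,b,c,d)}(g)=C_{(a,b,c,d)}(u_0(-z)_f\,g).\]
Choose $r>0$ in $F$, with comparable conjugates, such that the ideal $r(\cO+z\cO)$ lies in a fixed set of representatives of the narrow class group. Then $r$ is polynomially bounded and $\Nm(r)\ll\Nm(q)$. The matrix $s^{-1}\beta^\vee(r)u_0(-z)\in S_\beta$ has bottom row $(-r,rz)$, so its finite part lies in $U_0(\A_f)$ times a fixed compact set. Put
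\[m=ra,\qquad\gamma=\beta^\vee(1/r)\,u_\alpha(-b/3m),\qquad c_1=-\hs/3m.\]
Then $u_0(-z)_f\,g=\gamma_f\,sxg'$, with $x\in\cX(\A_f)$ and $g'$ in a fixed compact set. Also $(a,b,c,d)\cdot\gamma=(m,0,c_1,d_1)$, where $d_1-d/r^2$ is independent of $d$. The root of unity in \eqref{eq:Cequiv} is independent of $d$ too, because $W_w$ was chosen continuously. Hence, up to a scalar of absolute value one,
\begin{equation}\label{eq:arc}
E(\vartheta)=\tau(\gamma)\sum_{d_1}\psi_\infty(r^2\epsilon d_1)\,C_{(m,0,c_1,d_1)}(sxg').
\end{equation}

Next we absorb $\epsilon$ into the weight. Let $\lambda$ be a vector of the monomial basis of $V_n^\vee$. The function $d_1\mapsto\psi_\infty(r^2\epsilon d_1)\lambda$ is a tensor product of local functions with norms $\|\cdot\|_t\ll_t\rho_v^t$. Expand each of them by Lemma \ref{lem:expand}, and truncate at
\[\kappa_v\le\rho_vX^{\eta_0},\qquad\eta_0=\frac1{40[F:\Q]}.\]
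The error has supremum $O_t(X^{O(1)-\eta_0t})$, where the $O(1)$ is independent of $t$. Fix $t$ large. For large $X$, the error then contributes at most $\frac12E^*$ to \eqref{eq:arc}.

What remains is a sum of $X^{O(1)}$ polynomials $p\in\cP_\kappa$, each with $\|p(c_1,\cdot)\|_0\le X^{O(1)}$. Apply Lemma \ref{lem:step} to each. The character $\beta_2$ extends to $Q$ and is trivial on $S_\beta U$, which contains $sx'$. So the pairs occurring in $\cB'$ have
\begin{align*}
\mathsf H\asymp\Nm(mc')&\ll\Nm(a)\Nm(q)\prod_v\rho_vX^{\eta_0}\\
&=X^{1/40}\Nm(a)\prod_vR_v^{1/2}\ \asymp\ X^{1/40}(\Nm\hs)^{3/4}\ \ll\ X^{31/40}.
\end{align*}
Their leading coefficient $m$ is nonzero, so by \eqref{eq:cx} their complexity is at most $X^{4/5}$ for large $X$. We conclude that $E^*\le\frac12E^*+X^{O(1)}\cB(X^{4/5})$, which proves the proposition.
\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{thm:char}]
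By \eqref{eq:Phi} a cusp form is determined by its coefficients, and by Proposition \ref{prop:converse} they form a symmetric system. Conversely, take a symmetric system. Iterating Proposition \ref{prop:rec} gives
\begin{equation}\label{eq:final}
\cB(X)\le X^{5A}\,\cB(X_0),
\end{equation}
and $\cB(X_0)$ is finite by Lemma \ref{lem:reduce}. Given a pair $(w,g)$, put $X=2\den(g)(1+\|w\|)$. Then $w$ is polynomially bounded, and the complexity of the pair is $X^{O(1)}$ by \eqref{eq:cx}. So the system has polynomial growth, and Proposition \ref{prop:converse} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(C_w)$ be a symmetric system and let $\sigma\in\Aut(\C/L)$. The relations \eqref{eq:Cequiv} have coefficients in $L$. Indeed, the entries of $\tau(\gamma)$ lie in the Galois closure of $F$, up to a factor $(\Nm\nu(\gamma))^{1/2}$ in half-integral weight, and that factor is cyclotomic. So $(\sigma C_w)$ is a system.

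It is enough to check symmetry when $p$ is a tensor product of the $p_{ij}$ and $\eta$ takes rational values. Normalize $dx$ so that compact open subgroups have rational volume. The coordinates of $p(c,d)$ lie in $L$. The function $\omega(h)\eta$ takes cyclotomic values, by the usual formulas for the Weil representation on generators. Thus \eqref{eq:moment} is a finite $L$-linear combination of coordinates of the $C_w$, and replacing $C_w$ by $\sigma C_w$ replaces $f_c$ by $\sigma\circ f_c$. By Proposition \ref{prop:shimura}, $(\sigma C_w)$ is symmetric.

By Theorem \ref{thm:char}, $\Aut(\C/L)$ therefore acts semilinearly on $S_{\ell,n}(K')$, through its action on Fourier coefficients. This space is finite-dimensional, since by \eqref{eq:final} and Lemma \ref{lem:reduce} a form is determined by finitely many values $C_w(g)$. Choose coordinates of such values that form a basis of the dual space. Each element of the dual basis of $S_{\ell,n}(K')$ is fixed by every $\sigma$. The fixed field of $\Aut(\C/L)$ is $L$, so all Fourier coefficients of these elements are defined over $L$.
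\end{proof}

\end{document}
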